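# Global-in-time semiclassical regularity for the Hartree–Fock equation with Coulomb interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Hartree and Hartree–Fock equations with interaction $\pm|x|^{-a}$ and data of arbitrary size. For $0<a<4/3$, we prove that velocity moments of every real order $N\ge2$ grow at most polynomially in time, uniformly in $\hbar$. For $0<a\le1$, we deduce global propagation of weighted semiclassical Sobolev norms, uniformly in $\hbar$. Both ranges include the Coulomb and gravitational potentials. The previous ranges were $a\le4/5$ and $a<1/2$, respectively. The main tool is a momentum-localized interaction Morawetz estimate, combined with the Lieb–Thirring inequality in the relative coordinate of two particles.

## 1. Introduction

Let $0<\hbar\le1$, $h=2\pi\hbar$, $p=-i\hbar\nabla$ and $K(x)=\pm|x|^{-a}$. For an operator $B$ on $L^2(\mathbb R^3)$, define its density and exchange operator by
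$$\rho_B(x)=h^3B(x,x),\qquad X_B(x,y)=h^3K(x-y)B(x,y).$$
We study
$$i\hbar\,\partial_t\gamma=[H,\gamma],\qquad H=\tfrac12|p|^2+V-\kappa X_\gamma,\qquad V=K*\rho,\quad \rho=\rho_\gamma, \tag{1.1}$$
where $\kappa=0$ (Hartree) or $\kappa=1$ (Hartree–Fock). We always assume
$$0\le\gamma^{\rm in}\le C_\infty,\qquad h^3\operatorname{Tr}\gamma^{\rm in}=1. \tag{1.2}$$

As in [1], set
$$\|B\|_{\mathcal L^q}=h^{3/q}(\operatorname{Tr}|B|^q)^{1/q},\qquad M_N=h^3\operatorname{Tr}(|p|^N\gamma),\qquad m_n=1+|p|^n,$$
with $\mathcal L^\infty$ the operator norm. The quantum gradients are $\nabla_xB=[\nabla,B]$ and $\nabla_\xi B=[x/(i\hbar),B]$, and
$$\|\gamma\|_{\mathcal W^{1,q}(m_n)}=\|\gamma m_n\|_{\mathcal L^q}+\|\nabla_x(\gamma m_n)\|_{\mathcal L^q}+\|\nabla_\xi(\gamma m_n)\|_{\mathcal L^q}.$$
Norms of vectors of operators are summed over components.

### Previous results

All bounds in this list are uniform in $\hbar$.

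* **Global regularity.** Chong, Lafleche and Saffirio [1, Theorem 1.1] propagate $\mathcal W^{1,2}(m_n)\cap\mathcal W^{1,q}(m_n)$ and $\|\gamma m_n\|_{\mathcal L^\infty}$ for all times when $a<1/2$. They take $n$ even and $2\le q<\infty$, and assume a moment of order $N>3(n+a+1)/(1-a)$.
* **Local regularity.** For $a\le1$, the same authors propagate regularity on a short time interval [2].
* **Moments.** Even moments are propagated globally for $a\le4/5$, by Lafleche [3] for Hartree and by [1] for Hartree–Fock. For larger $a$, these results are local in time. The global Coulomb bound is explicitly left open in [3].
* **Small data.** Lafleche [4] treats the Coulomb Hartree equation globally under a smallness condition on spatial moments. The more recent bounds of Hadama–Hong [5] and Hadama [6] also concern small data.

The large-time Coulomb semiclassical limits in [7, 8] rely on regularity of the classical solution rather than of $\gamma$. For the classical Vlasov–Poisson system, global regularity and moment bounds are due to Pfaffelmoser [9] and Lions–Perthame [10]; Pallard [11] reached all orders $N>2$. To my knowledge, $a<1/2$ and $a\le4/5$ have remained the best ranges for the two quantum problems with large data.

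### New results

Put
$$\mathcal N_q(t)=\|\gamma(t)\|_{\mathcal W^{1,q}(m_n)}+\|\gamma(t)\|_{\mathcal W^{1,\min(q,2)}(m_n)}.$$
For $q\ge2$, this is the norm considered in [1]. Both theorems below hold for either sign of $K$, for $\kappa\in\{0,1\}$, and for all $t\ge0$.

**Theorem 1 (regularity).** *Let $0<a\le1$, let $n\ge4$ be even, and let $N>3(n+1)$. Assume (1.2) and*
$$M_N(0)+\|\gamma^{\rm in}m_n\|_{\mathcal L^\infty}\le C_0.$$
*The following hold with constants $C,c$ depending only on $C_0$, $C_\infty$ and the exponents, and not on $\hbar$.*

1. *We have $\|\gamma(t)m_n\|_{\mathcal L^\infty}+\|\rho(t)\|_{L^\infty}\le C\langle t\rangle^c$.*

2. *Let $q\in[1,\infty]$ if $a<1$, and $q\in(3,\infty]$ if $a=1$. If $\mathcal N_q(0)\le C_0$, then*
$$\mathcal N_q(t)\le\exp\big(C\langle t\rangle^c\big).$$

3. *Let $a=1$ and $q\in[1,3]$. If $\mathcal N_q(0)\le C_0$, then*
$$\mathcal N_q(t)\le\exp\big(C\langle t\rangle^c\sqrt{\log(e/\hbar)}\big).$$
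*The logarithmic factor can be dropped if also $\mathcal N_{q_0}(0)\le C_0$ for some $q_0>3$.*

*For $n=2$, part 2 and the bound on $\gamma m_2$ hold provided $a<1$ and $N>3(3+a)/(1-a)$.*

**Theorem 2 (moments).** *Let $0<a<4/3$ and let $N\ge2$ be real. Assume (1.2) and $M_N(0)\le C_0$. Then*
$$M_N(t)\le C\langle t\rangle^c,$$
*where $c=c(a,N)$ and $C=C(a,N,C_0,C_\infty)$.*

Theorem 1 contains the main theorem of [1] for every even $n\ge2$ and extends it to the Coulomb potential. For $n\ge4$ it also requires fewer moments.

The case $q=1$ is the relevant one for Slater determinants. If $\gamma$ is a projection of rank $\mathsf N=h^{-3}$ satisfying the hypotheses with $q=1$, then for $a<1$,
$$\operatorname{Tr}|[x,\gamma(t)]|+\operatorname{Tr}|[p,\gamma(t)]|\le \mathsf N\hbar\,e^{C\langle t\rangle^c}.$$
For $a=1$, the same holds up to a factor $\hbar^{-o(1)}$ on bounded time intervals. This is the semiclassical structure that Benedikter, Porta and Schlein [12] propagate for regular potentials.

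**Borrowed ideas.** Interaction Morawetz estimates and their frequency localization are due to Colliander, Keel, Staffilani, Takaoka and Tao [13]; see Planchon–Vega [14] for bilinear versions. The commutator scheme for the gradients follows [1, 2]. Lemma 6 is an operator Bernstein inequality in the spirit of Aleksandrov–Peller [15]. Weighting position and momentum differently, to gain the square root of a logarithm, is familiar in kinetic theory; see Iacobelli [16].

**Conventions.** We work on $[0,T]$ with $T\ge1$. Constants in $\lesssim$ are independent of $\hbar$ and $T$. The letter $A\ge1$ denotes a quantity bounded by $CT^c$, uniformly in $\hbar$, which may change from line to line. We fix a radial nonincreasing $\varphi\in C_c^\infty(\mathbb R^3)$, equal to $1$ on $\{|\xi|\le1\}$ and to $0$ on $\{|\xi|\ge2\}$.

## 2. Orbitals and energy

Write $h^3\gamma=\sum_j|\psi_j\rangle\langle\psi_j|$, and regard $\psi=(\psi_j)_j$ as an $\ell^2$-valued function. Then $\rho=|\psi|^2$. Inner products are antilinear in the first variable. For $u,v\in\ell^2$, define an operator on $\ell^2$ by
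$$Q(u,v)f=\langle v,u\rangle f-\kappa\langle v,f\rangle u,\qquad \|Q(u,v)\|\le2|u||v|.$$
Equation (1.1) becomes
$$i\hbar\,\partial_t\psi=\tfrac12|p|^2\psi+\mathbb V\psi,\qquad \mathbb V=K*Q(\psi,\psi). \tag{2.1}$$
For each $x$, the operator $\mathbb V(x)$ is self-adjoint on $\ell^2$. This lets us treat the direct and exchange terms together.

For $a<2$, the Young and Sobolev inequalities show that the nonlinearity is locally Lipschitz on $H^1(\mathbb R^3;\ell^2)$. The standard energy-space theory gives a unique local solution, which is the solution considered throughout. It conserves the mass and the energy
$$\tfrac12M_2+\tfrac12\iint K(x-y)\Big(|\psi(x)|^2|\psi(y)|^2-\kappa|\langle\psi(x),\psi(y)\rangle|^2\Big)dx\,dy.$$
For fixed $\hbar$, the operator $V-\kappa X_\gamma$ is bounded. Hence $H$ has a unitary propagator $U(t,s)$, and $\gamma(t)=U(t,0)\gamma^{\rm in}U(0,t)$. In particular,
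$$\sum_j|\langle f,\psi_j(t)\rangle_{L^2}|^2\le C_\infty h^3\|f\|_{L^2}^2. \tag{2.2}$$

The Lieb–Thirring inequality [17] states that, for operators on $L^2(\mathbb R^3)$,
$$0\le\Gamma\le\beta\quad\Longrightarrow\quad\int\Gamma(z,z)^{5/3}dz\lesssim\beta^{2/3}\operatorname{Tr}(-\Delta\,\Gamma). \tag{2.3}$$
Thus $\|\rho\|_{L^{5/3}}\lesssim M_2^{3/5}$. By the Hardy–Littlewood–Sobolev (HLS) inequality, the potential energy is at most $C\|\rho\|_{L^{6/(6-a)}}^2\lesssim M_2^{a/2}$ in absolute value. The solution is therefore global, and
$$\sup_t\big(M_2(t)+\|\rho(t)\|_{L^1\cap L^{5/3}}\big)\lesssim1. \tag{2.4}$$

## 3. Proof of Theorem 2

Set
$$b=\max(a,1)\in[1,4/3),\qquad k(z)=1+|z|^{-1-b}.$$
The mean value theorem in the radial variable gives
$$|K(z)-K(z')|\lesssim|z-z'|\,\big(k(z)+k(z')\big). \tag{3.1}$$
Define
$$\mathcal B(u,v)=\iint k(x-y)|u(x)|^2|v(y)|^2dx\,dy.$$
This is symmetric, and $\mathcal B^{1/2}$ is a seminorm in each argument. Since $6/(5-b)<5/3$, HLS and (2.4) give
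$$\mathcal B(\psi,\psi)\lesssim1. \tag{3.2}$$

Let $\Phi_\ell(x)=\ell^{-3}\langle x/\ell\rangle^{-4}$. Since $1+b<3$, we have $\Phi_1*|\cdot|^{-1-b}\lesssim|\cdot|^{-1-b}$. By scaling, $\Phi_\ell*k\lesssim k$ uniformly in $\ell>0$. Jensen's inequality then gives
$$\mathcal B(\Phi_\ell*|u|,v)\lesssim\mathcal B(u,v). \tag{3.3}$$

In this section $P,R,R'$ range over $\{1,2,4,\dots\}$. Let $\chi_1=\varphi(p)$ and $\chi_R=\varphi(p/R)-\varphi(2p/R)$ for $R\ge2$. Put
$$\psi_R=\chi_R\psi,\qquad\psi_R^\sharp=\sum_{R'\ge R/8}\psi_{R'},\qquad\psi_R^\flat=\psi-\psi_R^\sharp.$$
Thus $\psi_R^\flat=0$ for $R\le8$. For $R\ge16$, the function $\psi_R^\flat=\varphi(16p/R)\psi$ has momentum support in $\{|p|\le R/8\}$. By (3.3),
$$\mathcal B(\psi_R^\sharp,v)+\mathcal B(\psi_R^\flat,v)\lesssim\mathcal B(\psi,v). \tag{3.4}$$

We will estimate
$$\mu_R=\sup_{[0,T]}\|\psi_R\|_{L^2}^2,\qquad J_R=\int_0^T\mathcal B(\psi_R^\sharp,\psi)\,dt,\qquad \nu_R=\|\psi_R(0)\|_{L^2}^2+\frac{J_R}R.$$

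### 3.1. Localized mass and momentum

Let $\rho_R=|\psi_R|^2$ and $\mathbf j_R=\operatorname{Re}\langle\psi_R,p\psi_R\rangle$. We have
$$\partial_t\psi_R=\tfrac{i\hbar}2\Delta\psi_R+F_R,\qquad F_R=(i\hbar)^{-1}\chi_R\mathbb V\psi.$$
The function $\psi_R$ is $C^1$ in time with values in every Sobolev space, which justifies the computations below. The contributions of $F_R$ to $\partial_t\rho_R$ and $\partial_t\mathbf j_R$ are, respectively,
$$s_R=2\operatorname{Re}\langle\psi_R,F_R\rangle,\qquad S_R=\operatorname{Re}\big(\langle F_R,p\psi_R\rangle+\langle\psi_R,pF_R\rangle\big).$$

**Lemma 3.** *We have*
$$\int_0^T\big(R\|s_R\|_{L^1}+\|S_R\|_{L^1}\big)dt\lesssim J_R.$$
*In particular, $\mu_R\lesssim\nu_R$.*

*Proof.* Let $g,g'$ be any of the self-adjoint multipliers $\chi_R$ and $R^{-1}p_j\chi_R$. Since $\mathbb V(x)$ is self-adjoint, we have pointwise in $x$
$$\langle g'\psi,g\mathbb V\psi\rangle-\langle g'\mathbb V\psi,g\psi\rangle=\langle g'\psi,[g,\mathbb V]\psi\rangle-\langle[g',\mathbb V]\psi,g\psi\rangle.$$
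It therefore suffices to prove, with $f=g'\psi$, that
$$\frac1\hbar\int|f|\,\big|[g,\mathbb V]\psi\big|\,dx\lesssim\frac1R\,\mathcal B(\psi_R^\sharp,\psi). \tag{3.5}$$

Let $\ell=\hbar/R$. The convolution kernel $G$ of $g$ or $g'$ satisfies $(1+|x|/\ell)|G(x)|\lesssim\Phi_\ell(x)$. Given $\ell^2$-valued functions $u_1,u_2,u_3$, put $\Omega=k*(|u_1||u_2|)$. By (3.1),
$$\frac1\hbar\big|[g,K*Q(u_1,u_2)]u_3\big|\lesssim\frac1R\Big(\Omega\,(\Phi_\ell*|u_3|)+\Phi_\ell*(\Omega|u_3|)\Big).$$
Multiply by $|f|$ and integrate, moving the last convolution onto $|f|$. Cauchy–Schwarz for the measure $k(x-y)\,dx\,dy$ and (3.3) give
$$\frac1\hbar\int|f|\,\big|[g,K*Q(u_1,u_2)]u_3\big|\lesssim\frac1R\,\mathcal B(f,u_1)^{1/2}\,\mathcal B(u_3,u_2)^{1/2}. \tag{3.6}$$
The same bound holds with $u_1$ and $u_2$ interchanged on the right.

Expand each of the three copies of $\psi$ in $[g,K*Q(\psi,\psi)]\psi$ as $\psi_R^\sharp+\psi_R^\flat$. The term with three factors $\psi_R^\flat$ vanishes. Indeed, for $R\ge16$, both $\psi_R^\flat$ and $(K*Q(\psi_R^\flat,\psi_R^\flat))\psi_R^\flat$ have momenta at most $3R/8$, whereas $g$ is supported in $\{|p|\ge R/2\}$.

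In every other term, some $u_i$ equals $\psi_R^\sharp$. Choose the version of (3.6) that places this factor in the second $\mathcal B$. For the first $\mathcal B$, note that $f=g'\psi_R^\sharp$, so $\mathcal B(f,\cdot)\lesssim\mathcal B(\psi_R^\sharp,\cdot)$. Now (3.4) gives (3.5).

The last assertion follows from $\frac d{dt}\int\rho_R=\int s_R$. ∎

### 3.2. The interaction estimate

**Lemma 4.** *Let $I(R,P)=\int_0^T\mathcal B(\psi_R,\psi_P)\,dt$. For $P\le R$,*
$$I(R,P)\lesssim T\mu_R+(T\mu_R)^{b/2}\,(R\nu_R\nu_P)^{1-b/2}\,P^{5b/2-2}. \tag{3.7}$$

*Proof.* Introduce the two-particle function and its relative density,
$$\Psi(z,x_0)=\psi_R(x_0+\tfrac z2)\otimes\psi_P(x_0-\tfrac z2),\qquad \sigma(z)=\int|\Psi(z,x_0)|^2dx_0.$$
Then $\mathcal B(\psi_R,\psi_P)=\int k\sigma$.

*Step 1: the Morawetz identity.* For $r>0$, let $\phi(z)=(r^2+|z|^2)^{1/2}$. Direct computation gives
$$|\nabla\phi|\le1,\qquad\nabla^2\phi\ge r^2\phi^{-3}\,\mathrm{Id},\qquad-\Delta^2\phi=15r^4\phi^{-7}.$$
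Define
$$\begin{aligned}\mathcal M&=\iint\nabla\phi(x-y)\cdot\big(\mathbf j_R(x)\rho_P(y)-\rho_R(x)\mathbf j_P(y)\big)dx\,dy\\&=2\hbar\operatorname{Im}\iint\nabla\phi(z)\cdot\langle\Psi,\nabla_z\Psi\rangle\,dz\,dx_0.\end{aligned}$$
The free part of the equation for $\Psi$ is $\partial_t\Psi=i\hbar(\Delta_z+\frac14\Delta_{x_0})\Psi$. By the virial identity, its contribution to $\mathcal M'$ is
$$D_r=\hbar^2\iint\Big(4\sum_{i,j}\partial_i\partial_j\phi\,\langle\partial_{z_i}\Psi,\partial_{z_j}\Psi\rangle-\Delta^2\phi\,|\Psi|^2\Big)dz\,dx_0.$$
Consequently,
$$rD_r\gtrsim\hbar^2\iint_{|z|\le2r}\big(|\nabla_z\Psi|^2+r^{-2}|\Psi|^2\big)dz\,dx_0. \tag{3.8}$$

Since $\|\mathbf j_R\|_{L^1}\le2R\mu_R$, we have $|\mathcal M|\lesssim R\mu_R\mu_P$. The first formula for $\mathcal M$ also gives
$$|\mathcal M'-D_r|\lesssim\mu_P\big(\|S_R\|_{L^1}+P\|s_R\|_{L^1}\big)+\mu_R\big(\|S_P\|_{L^1}+R\|s_P\|_{L^1}\big).$$
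By Lemma 3 and $P\le R$, we conclude that, uniformly in $r$,
$$\int_0^TD_r\,dt\lesssim R\nu_R\nu_P. \tag{3.9}$$

*Step 2: the Pauli bound in the relative coordinate.* On $L^2(\mathbb R^3_z)$, let
$$\Gamma=\sum_{i,j}\int|\Psi_{ij}(\cdot,x_0)\rangle\langle\Psi_{ij}(\cdot,x_0)|\,dx_0.$$
Its diagonal is $\sigma$. The family $\psi_P$ satisfies (2.2), because $0\le\chi_P\le1$. Applying (2.2) in the variable $y=x_0-z/2$ gives
$$\sum_j\Big|\int\overline{f(z)}\,\Psi_{ij}(z,x_0)\,dz\Big|^2\le8C_\infty h^3\int|f(z)|^2\,|\psi_{R,i}(x_0+\tfrac z2)|^2dz.$$
Summing in $i$ and integrating in $x_0$, we obtain
$$0\le\Gamma\le8C_\infty h^3\mu_R.$$
Apply (2.3) to $\varphi(z/r)\,\Gamma\,\varphi(z/r)$ and use (3.8). The powers of $\hbar$ match, and
$$\int_{|z|\le r}\sigma^{5/3}dz\lesssim\mu_R^{2/3}\,rD_r.$$
Hölder's inequality and (3.9) yield
$$\int_0^T\!\!\int_{|z|\le r}\sigma\lesssim\beta_1r^{9/5},\qquad\beta_1=(T\mu_R)^{2/5}(R\nu_R\nu_P)^{3/5}. \tag{3.10}$$

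*Step 3: summation over scales.* Apply (2.2) with $f$ a translate of the kernel of $\chi_P$. This gives $\|\rho_P\|_{L^\infty}\lesssim P^3$, hence $\sigma\lesssim\mu_RP^3$ and
$$\int_0^T\!\!\int_{|z|\le r}\sigma\lesssim\beta_2r^3,\qquad\beta_2=T\mu_RP^3. \tag{3.11}$$
Since $9/5<1+b<3$, the singular part of $k$ contributes at most a constant times
$$\sum_{r\in2^{\mathbb Z}}r^{-1-b}\min(\beta_1r^{9/5},\beta_2r^3)\lesssim\beta_1^{(10-5b)/6}\beta_2^{(5b-4)/6}.$$
This is the second term of (3.7). The constant part of $k$ contributes at most $T\mu_R\mu_P\le T\mu_R$. ∎

### 3.3. Iteration

Let $\delta=4-3b\in(0,1]$. We claim that, for every $s\ge1$,
$$\nu_R\le AR^{-s}\ \text{ for all }R\quad\Longrightarrow\quad J_R/R\le AR^{-s-\delta/4}\ \text{ for all }R. \tag{3.12}$$

Assume the left side and put $\bar s=\max(s,2)$. Lemma 3 and (2.4) give $\mu_R\le AR^{-\bar s}$. After inserting these bounds, the second term of (3.7) is a pure power of $P$. It is therefore largest at $P=1$ or at $P=R$.

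At $P=1$, it is at most
$$AR^{1-s}R^{-\frac b2(1+\bar s-s)}\le AR^{1-s-1/2}.$$
At $P=R$, it is at most $AR^{1-s+\theta}$, where
$$\theta=2b-2+s(b-1)-\tfrac b2\bar s=\begin{cases}b-2+s(b-1),&s\le2,\\ 2b-2-s(1-\frac b2),&s\ge2.\end{cases}$$
This is maximal at $s=2$, where it equals $-\delta$. The first term of (3.7) is at most $AR^{-s}$. By symmetry of $I$, for all $R$ and $P$,
$$I(R,P)\le A\max(R,P)^{1-s-\delta/2}.$$
The triangle inequality now gives
$$J_R^{1/2}\le\sum_{R'\ge R/8}\sum_PI(R',P)^{1/2}\le A\sum_{R'\ge R/8}\log(2R')\,(R')^{(1-s-\delta/2)/2}\le AR^{(1-s-\delta/4)/2}.$$
This proves (3.12).

By (3.2) and (3.4), $J_R\lesssim T$. Moreover, $\sum_RR^N\|\psi_R(0)\|_{L^2}^2\lesssim1$. So the hypothesis of (3.12) holds with $s=1$, and each application replaces $s$ by $\min(N,s+\delta/4)$. After finitely many steps we reach $s=N$. One more application gives $J_R/R\le AR^{-N-\delta/4}$. Therefore
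$$\sup_{[0,T]}M_N\lesssim\sum_RR^N\nu_R\le A.$$
This proves Theorem 2. ∎

## 4. Operator estimates

From now on $0<a\le1$, $n\ge2$ is even, and $N>3(n+1)$. Write
$$m=m_n,\qquad w=\langle p\rangle,\qquad\|B\|_{q,s}=\|Bw^s\|_{\mathcal L^q},\qquad\operatorname{ad}^\alpha=\prod_j[p_j,\cdot\,]^{\alpha_j}.$$
The weights $m$ and $w^n$ define equivalent norms.

### 4.1. Standard facts

We use Hölder's inequality in $\mathcal L^q$, the inclusion of Schatten classes, and the Kato–Seiler–Simon inequality [18, Theorem 4.1]. The last two read
$$\|B\|_{\mathcal L^q}\le h^{3/q-3/r}\|B\|_{\mathcal L^r}\qquad(r\le q), \tag{4.1}$$
$$\|g(p)f(x)\|_{\mathcal L^q}\le\|g\|_{L^q}\|f\|_{L^q}\qquad(2\le q\le\infty). \tag{4.2}$$

Suppose $B^*=\pm B$. The three-lines theorem gives $\|w^sBw^{s'}\|_{\mathcal L^q}\le\|B\|_{q,s+s'}$ for $s,s'\ge0$. The operator $\operatorname{ad}^\alpha B$ is again self-adjoint or skew-adjoint, and
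$$\|\operatorname{ad}^\alpha B\|_{q,s}\lesssim\|B\|_{q,s+|\alpha|},\qquad\rho_{\operatorname{ad}^\alpha B}=(-i\hbar\partial)^\alpha\rho_B,\qquad\operatorname{ad}^\alpha X_B=X_{\operatorname{ad}^\alpha B}. \tag{4.3}$$
For such $B$, we also have
$$\Big|\int f\rho_B\Big|\le\big\|w^{-s/2}|f|^{1/2}\big\|_{\mathcal L^{2q'}}^2\|B\|_{q,s}.$$
By (4.2) and duality,
$$\|\rho_B\|_{L^q}\lesssim\|B\|_{q,s}\qquad(1\le q\le\infty,\ s>3/q'). \tag{4.4}$$

As in [1, Proposition 3.1], the Araki–Lieb–Thirring inequality gives
$$\|\gamma\|_{r,s}^r\le h^3\operatorname{Tr}(w^{rs/2}\gamma^rw^{rs/2})\lesssim1+M_{rs}\qquad(2\le r<\infty). \tag{4.5}$$

Finally, $m$ is a polynomial, so Taylor's formula gives, for any $B$,
$$Bm=\sum_{|\alpha|\le n}m^{(\alpha)}\operatorname{ad}^\alpha B,\qquad m^{(\alpha)}=\frac{(-1)^{|\alpha|}}{\alpha!}(\partial^\alpha m)(p),\qquad|m^{(\alpha)}|\lesssim w^{n-|\alpha|}. \tag{4.6}$$

### 4.2. The exchange term

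The exchange estimates used in [1] carry a factor $\hbar^{1/2-a}$. The following ones are uniform up to $a=1$.

**Lemma 5.**

*(a) If $B^*=\pm B$ and $s>1$, then $\hbar^{-1}\|X_B\|_{\mathcal L^\infty}\lesssim\|B\|_{3,s}$.*

*(b) If $B$ and $G$ are self-adjoint and $1\le q\le\infty$, then*
$$\hbar^{-1}\|[X_B,G]\|_{q,n}\lesssim\big(\|G\|_{2,n}+\|G\|_{\infty,n}\big)\big(\|B\|_{q,n}+\|B\|_{\min(q,2),n}\big).$$

*Proof.* (a) The Fourier transform $\widehat K(\zeta)$ is a multiple of $|\zeta|^{a-3}$. Thus, as quadratic forms,
$$X_B=C_a\hbar^{3-a}\int|\eta|^{a-3}\,e^{i\eta\cdot x/\hbar}Be^{-i\eta\cdot x/\hbar}\,d\eta.$$
It follows that
$$|\langle u,X_Bv\rangle|\lesssim\hbar^{3-a}\|B\|_{\infty,s}\int|\eta|^{a-3}\|\langle p-\eta\rangle^{-s/2}u\|_{L^2}\|\langle p-\eta\rangle^{-s/2}v\|_{L^2}\,d\eta.$$
Since $s>a$, we have $\sup_\xi\int|\eta|^{a-3}\langle\xi-\eta\rangle^{-s}d\eta<\infty$. Cauchy–Schwarz and (4.1) give
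$$\|X_B\|_{\mathcal L^\infty}\lesssim\hbar^{3-a}\|B\|_{\infty,s}\lesssim\hbar^{2-a}\|B\|_{3,s}\le\hbar\|B\|_{3,s}.$$

(b) Split $K=K_1+K_2$, where $\widehat K_1(\zeta)=\varphi(\hbar^2\zeta)\widehat K(\zeta)$. Then
$$\|\widehat K_1\|_{L^1}\lesssim\hbar^{-2a}\le\hbar^{-2},\qquad\|K_2\|_{L^2}\lesssim\hbar^{3-2a}\le\hbar.$$
Write $X_B=X_B^1+X_B^2$ accordingly. The Fourier representation gives $\|X_Z^1\|_{\mathcal L^q}\lesssim\hbar\|Z\|_{\mathcal L^q}$ for every operator $Z$. By (4.3) and (4.6),
$$\|X_B^1\|_{\mathcal L^q}+\|w^{-n}X_B^1m\|_{\mathcal L^q}\lesssim\hbar\|B\|_{q,n}. \tag{4.7}$$

The Sobolev inequalities $\|u\|_{L^\infty}\lesssim\hbar^{-3/2}\|w^2u\|_{L^2}$ and $\|u\|_{L^4}\lesssim\hbar^{-3/4}\|wu\|_{L^2}$ imply
$$\|w^{-s}f(x)w^{s-2}\|_{\mathcal L^\infty}\lesssim\hbar^{-3/2}\|f\|_{L^2},\qquad s=0,1,2.$$
Apply this with $f=K_2(\cdot-y)$ to the function $Z(\cdot,y)$, then square and integrate in $y$. We get
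$$\|w^{-s}X_Z^2\|_{\mathcal L^2}\lesssim\hbar^{5/2}\|w^{2-s}Z\|_{\mathcal L^2}.$$
Taking $Z=\operatorname{ad}^\alpha B$ and $s=\min(|\alpha|,2)$ in (4.6) gives
$$\|X_B^2\|_{\mathcal L^2}+\|w^{-n}X_B^2m\|_{\mathcal L^2}\lesssim\hbar^{5/2}\|B\|_{2,n}. \tag{4.8}$$

Now write
$$[X_B,G]m=X_B(Gm)-(Gw^n)(w^{-n}X_Bm).$$
The contribution of $X^1$ is controlled by (4.7). For $X^2$ and $q\ge2$, use (4.8) and $\|\cdot\|_{\mathcal L^q}\lesssim\hbar^{-3/2}\|\cdot\|_{\mathcal L^2}$.

For $X^2$ and $q<2$, use Hölder's inequality with $1/q=1/2+1/r$. Here $r\ge2$, so $\|G\|_{r,n}\le\|G\|_{2,n}+\|G\|_{\infty,n}$. Conclude using (4.8) and the bound $\hbar^{3/2}\|B\|_{2,n}\lesssim\|B\|_{q,n}$ from (4.1). ∎

### 4.3. Commutators with the force

Let $\Pi_\lambda$, $\lambda\in2^{\mathbb Z}$, be the usual Littlewood–Paley projections onto frequencies $|\zeta|\sim\lambda$, with no $\hbar$-scaling. Then
$$\|\Pi_\lambda\partial^\alpha V\|_{L^r}\lesssim\lambda^{|\alpha|+a-3}\|\Pi_\lambda\rho\|_{L^r}. \tag{4.9}$$
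Define
$$L(t)=\sum_\lambda\lambda^{a-1}\|\Pi_\lambda\rho(t)\|_{L^\infty}.$$
In particular, $\|\nabla^2V\|_{L^\infty}\lesssim L$.

**Lemma 6.** *For $1\le q\le\infty$,*
$$\hbar^{-1}\|[\partial_jV,B]\|_{\mathcal L^q}\lesssim L\,\|\nabla_\xi B\|_{\mathcal L^q}.$$

*Proof.* By (4.9), it suffices to prove
$$\|[f,B]\|_{\mathcal L^q}\lesssim\lambda\|f\|_{L^\infty}\|[x,B]\|_{\mathcal L^q}$$
when $\widehat f$ is supported in $\{|\zeta|\le2\lambda\}$. By a unitary dilation, we may take $\lambda=1$.

Write $\varphi(z)=\int\omega(\zeta)e^{i\zeta\cdot z}d\zeta$, where $\omega$ is Schwartz and $\int\omega=1$. The operator
$$B'=\int\omega(\zeta)\,e^{i\zeta\cdot x}Be^{-i\zeta\cdot x}d\zeta$$
has kernel $\varphi(x-y)B(x,y)$. Since $\|e^{i\zeta\cdot x}Be^{-i\zeta\cdot x}-B\|_{\mathcal L^q}\le|\zeta|\,\|[x,B]\|_{\mathcal L^q}$, we have $\|B-B'\|_{\mathcal L^q}\lesssim\|[x,B]\|_{\mathcal L^q}$. This controls $[f,B-B']$.

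The kernel of $[f,B']$ is $\sum_ig_i(x,x-y)\,[x_i,B](x,y)$, where
$$g_i(x,z)=\varphi(z)\int_0^1\partial_if(x-\theta z)\,d\theta=\int\omega_i(x,\zeta)e^{i\zeta\cdot z}d\zeta.$$
Bernstein's inequality and integration by parts in $z$ give $|\omega_i(x,\zeta)|\lesssim\langle\zeta\rangle^{-4}\|f\|_{L^\infty}$. The required bound follows from
$$[f,B']=\sum_i\int\omega_i(x,\zeta)\,e^{i\zeta\cdot x}[x_i,B]e^{-i\zeta\cdot x}\,d\zeta.\qquad∎$$

## 5. Proof of Theorem 1

### 5.1. Weighted bounds for the propagator

Theorem 2 gives $M_N\le A$ on $[0,T]$. By (4.3)–(4.5),
$$\|(\hbar\nabla)^l\rho\|_{L^r}\le A\qquad\text{if }2\le r<\infty\text{ and }r(l+3)<N+3. \tag{5.1}$$
The Leibniz rule applied to $\rho=|\psi|^2$ also gives $\|(\hbar\nabla)^l\rho\|_{L^1}\le A$ when $2l\le N$.

Since $N>3(n+1)$, we can fix $r_0>3$ with $r_0(n+2)<N+3$. Then
$$\|(\hbar\nabla)^l\rho\|_{L^1\cap L^{r_0}}\le A\qquad(0\le l\le n-1). \tag{5.2}$$
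Because $\nabla K\in L^{r_0'}+L^\infty$, it follows that
$$\hbar^{-1}\|\operatorname{ad}^\alpha V\|_{\mathcal L^\infty}\le A\qquad(1\le|\alpha|\le n).$$
For the same $\alpha$, Lemma 5(a) with $s=N/3-n>1$, together with (4.3) and (4.5), gives
$$\hbar^{-1}\|\operatorname{ad}^\alpha X_\gamma\|_{\mathcal L^\infty}\lesssim\|\gamma\|_{3,N/3}\le A.$$

Let $W=V-\kappa X_\gamma$. By (4.6), $\|w^{1-n}[W,m]\|_{\mathcal L^\infty}\le\hbar A$. Taking adjoints and interpolating, we get
$$\hbar^{-1}\|[m,W]u\|_{L^2}\le A\|mu\|_{L^2}^{1-1/n}\|u\|_{L^2}^{1/n}.$$
In particular, $W$ is bounded on $H^n$, so $U(t,s)$ preserves $H^n$.

Suppose $\|mu\|_{L^2}=1$, and let $y=\sup_{t\in[0,T]}\|mU(t,s)u\|_{L^2}$. Duhamel's formula gives $y\le1+ATy^{1-1/n}$, hence $y\le A$. Thus $\|mU(t,s)m^{-1}\|_{\mathcal L^\infty}\le A$, and
$$\|U(t,s)BU(s,t)\|_{q,n}\le A\|B\|_{q,n}\qquad(1\le q\le\infty,\ s,t\in[0,T]). \tag{5.3}$$

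We conclude that $\|\gamma(t)\|_{\infty,n}\le A$. By (4.5) and interpolation,
$$\|\gamma(t)\|_{r,n}\le A\qquad(2\le r\le\infty). \tag{5.4}$$
If $n\ge4$, then (4.4) gives $\|\rho\|_{L^\infty}\le A$. This proves part 1.

### 5.2. First bounds on $L$

Let $\Lambda=1+\sup_{[0,T]}L$. Frequencies $\lambda\le1$ contribute $O(1)$ to $L$, because $\|\Pi_\lambda\rho\|_{L^\infty}\lesssim\lambda^3$.

If $a<1$ and $n\ge4$, the bound $\|\rho\|_{L^\infty}\le A$ gives $\Lambda\le A$.

If $a=1$ and $n\ge4$, then for every $r\in(3,\infty]$,
$$\|\Pi_\lambda\rho\|_{L^\infty}\lesssim\min\big(A,\lambda^{3/r-1}\|\nabla\rho\|_{L^r}\big).$$
Summing over $\lambda$ gives
$$L\le A\log\big(e+\|\nabla\rho\|_{L^r}\big). \tag{5.5}$$
With $r=r_0$, (5.2) yields $\Lambda\le A\log(e/\hbar)$.

If $n=2$, the hypothesis on $N$ reads $N+3>12/(1-a)$. So (5.1) holds for $l=0,1$ and some $r>3/(1-a)$. Bernstein's inequality and (4.9) give
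$$\Lambda+\sup_{[0,T]}\hbar\|\nabla^3V\|_{L^\infty}\le A. \tag{5.6}$$

In all cases $\Lambda$ is finite.

### 5.3. Commuting the force with the weight

Fix $q\in[1,\infty]$ with $\mathcal N_q(0)\le C_0$. Put
$$\|B\|_*=\|B\|_{q,n}+\|B\|_{\min(q,2),n},\qquad\mathcal X=1+\|\nabla_x\gamma\|_*,\qquad\mathcal Y=1+\|\nabla_\xi\gamma\|_*.$$
By (5.3), $\|\gamma\|_*\le A$. Also $\nabla_x(\gamma m)=(\nabla_x\gamma)m$ and $\nabla_\xi(\gamma m)=(\nabla_\xi\gamma)m+\gamma(\nabla m)(p)$. Hence $\mathcal X(0)+\mathcal Y(0)\lesssim1$, and it suffices to bound $\mathcal X+\mathcal Y$.

For fixed $\hbar$, the function $\mathcal X$ is bounded on $[0,T]$, because $M_{2n+2}$ is bounded.

**Lemma 7.** *For $r\in\{q,\min(q,2)\}$,*
$$\hbar^{-1}\|\gamma[\partial_jV,m]\|_{\mathcal L^r}\le A(L+\mathcal X).$$

*Proof.* By (4.6), we must bound $\gamma m^{(\alpha)}f_\alpha$, where
$$f_\alpha=\hbar^{|\alpha|-1}\partial^\alpha\partial_jV,\qquad1\le|\alpha|\le n.$$
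For $|\alpha|=1$, use $\|f_\alpha\|_{L^\infty}\lesssim L$. For $n=2$, the remaining terms are covered by (5.6).

Assume now that $n\ge4$ and $|\alpha|\ge2$. By (5.4) and Hölder's inequality,
$$\|\gamma m^{(\alpha)}f_\alpha\|_{\mathcal L^r}\le A\|w^{-2}f_\alpha\|_{\mathcal L^{\max(r,2)}}.$$

Suppose $r\le2$. The symbol of $\nabla^2K$ is $O(|\zeta|^{a-1})$, which is square integrable near zero and bounded at infinity. Thus (4.2) and (5.2) give
$$\|w^{-2}f_\alpha\|_{\mathcal L^2}\lesssim\|f_\alpha\|_{L^2}\lesssim\|(\hbar\nabla)^{|\alpha|-1}\rho\|_{L^1\cap L^2}\le A.$$

Suppose $r>2$, and set $\lambda_0=\hbar^{-3/2}$. By (4.1) and (4.2),
$$\|w^{-2}f_\alpha\|_{\mathcal L^r}\lesssim\sum_{\lambda\le\lambda_0}\|\Pi_\lambda f_\alpha\|_{L^r}+\hbar^{-3/2}\sum_{\lambda>\lambda_0}\|\Pi_\lambda f_\alpha\|_{L^2}.$$
In every Lebesgue norm, (4.9) gives
$$\|\Pi_\lambda f_\alpha\|\lesssim\lambda^{a-1}(\hbar\lambda)^{|\alpha|-1}\|\Pi_\lambda\rho\|.$$
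We distinguish three ranges.

* For $\lambda\le1$, we have $\|\Pi_\lambda f_\alpha\|_{L^r}\le A\lambda^a$, which is summable.

* For $1<\lambda\le\lambda_0$, (4.3) and (4.4) give $\|(\hbar\nabla)^l\nabla\rho\|_{L^r}\lesssim\mathcal X$ for $0\le l\le n-4$. Hence
$$\|\Pi_\lambda f_\alpha\|_{L^r}\lesssim\lambda^{-1}\langle\hbar\lambda\rangle^3\mathcal X\lesssim(\lambda^{-1}+\hbar^3\lambda^2)\,\mathcal X.$$
The sum over this range is $O(\mathcal X)$.

* For $\lambda>\lambda_0$, use (5.1) in $L^2$ with $l=n+2$. This is allowed because $N>3n+3\ge2n+7$. We obtain $\|\Pi_\lambda f_\alpha\|_{L^2}\le A(\hbar\lambda)^{-3}$, and the sum over this range is at most $A\hbar^{3/2}$.

Together, these bounds prove the lemma. ∎

### 5.4. The gradient estimates

The self-adjoint operator $G=\nabla_{x_j}\gamma$ satisfies
$$i\hbar\,\partial_tG=[H,G]+[\partial_jV,\gamma]-\kappa[X_G,\gamma]. \tag{5.7}$$

For $\nabla_\xi\gamma$ we use difference quotients, since no spatial moments are assumed. For $0<\varepsilon\le1$, put
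$$\tau_\varepsilon B=e^{-i\varepsilon x_j/\hbar}Be^{i\varepsilon x_j/\hbar},\qquad D_\varepsilon=\frac{\tau_\varepsilon\gamma-\gamma}{\varepsilon}.$$
The map $\tau_\varepsilon$ shifts $p_j$ by $\varepsilon$, so it is uniformly bounded for $\|\cdot\|_*$. Since $D_\varepsilon=\int_0^1\tau_{\theta\varepsilon}\nabla_{\xi_j}\gamma\,d\theta$, we have $\|D_\varepsilon\|_*\lesssim\mathcal Y$. Conjugating (1.1) gives
$$i\hbar\,\partial_tD_\varepsilon=[H,D_\varepsilon]-i\hbar\,\tau_\varepsilon G-\kappa[X_{D_\varepsilon},\tau_\varepsilon\gamma].$$
Duhamel's formula, (5.3), (5.4) and Lemma 5(b) yield
$$\|D_\varepsilon(t)\|_*\le A+A\int_0^t\big(\mathcal X+\|D_\varepsilon\|_*\big)ds.$$
By Grönwall's lemma, $\|D_\varepsilon\|_*$ is bounded independently of $\varepsilon$. Weak lower semicontinuity of Schatten norms then shows that $\mathcal Y$ is bounded on $[0,T]$ for fixed $\hbar$, and that
$$\mathcal Y(t)\le A+A\int_0^t(\mathcal X+\mathcal Y)\,ds. \tag{5.8}$$

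For the force term in (5.7), write
$$[\partial_jV,\gamma]m=[\partial_jV,\gamma m]-\gamma[\partial_jV,m].$$
Duhamel's formula, (5.3), and Lemmas 5(b), 6 and 7 give
$$\mathcal X(t)\le A+A\int_0^t(\mathcal X+\Lambda\mathcal Y)\,ds. \tag{5.9}$$

By (5.8) and (5.9), the function $\mathcal Z=\mathcal X+\sqrt\Lambda\,\mathcal Y$ satisfies
$$\mathcal Z(t)\le A\sqrt\Lambda\,\Big(1+\int_0^t\mathcal Z\,ds\Big).$$
Consequently,
$$\sup_{[0,T]}\,(\mathcal X+\mathcal Y)\le\exp\big(A\sqrt\Lambda\big). \tag{5.10}$$

If $a<1$, then $\Lambda\le A$ by Section 5.2. This proves part 2 for $a<1$, including the statement for $n=2$.

If $a=1$, then $\Lambda\le A\log(e/\hbar)$. This proves the first assertion of part 3.

Finally, let $a=1$ and $q>3$. By (4.4), $\|\nabla\rho\|_{L^q}\lesssim\mathcal X$. Combining (5.5) and (5.10), we get
$$\Lambda\le A\log\Big(e+\sup_{[0,T]}\mathcal X\Big)\le A\sqrt\Lambda.$$
Since $\Lambda$ is finite, it follows that $\Lambda\le A$. Inserting this into (5.10) proves part 2 for the Coulomb potential.

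The quantity $\Lambda$ does not depend on $q$. Once it is bounded using one exponent $q_0>3$, (5.10) gives a uniform bound for every $q$ with $\mathcal N_q(0)\le C_0$. This proves the last assertion of part 3 and completes the proof of Theorem 1. ∎
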